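\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\dC}{\mathbb{C}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\uG}{\underline{G}}
\newcommand{\Oe}{O_\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gin}{Gin}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
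\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}

\title[Bulk universality for non-hermitian polynomials]{Bulk universality for non-hermitian polynomials in Wigner and i.i.d.\ random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a noncommutative polynomial with complex coefficients in real or complex Wigner matrices, or in matrices with i.i.d.\ entries and their adjoints. The entries have mean zero, unit variance and finite moments, and may be discrete. We prove that, away from finitely many algebraic arcs, the eigenvalues converge at scale $n^{-1/2}$ to the Ginibre point process, unless the polynomial is composite or has a transposition symmetry. Composite polynomials give unions of independent Ginibre processes. The proof deforms the model into the spherical ensemble. We also show that the Brown measure of a non-composite polynomial in free semicircular variables is absolutely continuous outside one straight line.
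\end{abstract}

\maketitle

\section{Introduction}

We first describe the model. Fix signs $\omega_1,\dots,\omega_g\in\{-1,1\}$. A \emph{Wigner family} is a tuple $H=(H_1,\dots,H_g)$ of $n\times n$ hermitian random matrices with $H_j^\top=\omega_jH_j$ such that the vectors
$$
h_{ab}=\sqrt n\,\big(H_j(a,b)\big)_{1\le j\le g},\qquad a\le b,
$$
are independent and centered, each of their moments is bounded uniformly in $a,b,n$, and $\dE h_{ab}h_{ab}^*=I_g$ for $a<b$. The coordinates of $h_{ab}$ need not be independent. Consider independent real Wigner matrices, complex Wigner matrices (with $\dE W_{ab}^2=0$) and matrices with i.i.d.\ real or complex entries. Splitting them into real and imaginary, symmetric and antisymmetric parts shows that they, and their adjoints, are linear combinations of the members of one Wigner family.

Let $p$ be a nonconstant complex polynomial in $g$ noncommuting variables. Let $x=(x_1,\dots,x_g)$ be free standard semicircular variables, with trace $\tau$. The \emph{Brown measure} $\mu_p$ is the probability measure on $\dC$ such that $\int\log|z-\lambda|\,d\mu_p(\lambda)=\tau\log|z-p(x)|$, see \cite{Br}. We study the point process
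$$
\Pi_n(p,z)=\sum_{\lambda}\delta_{\sqrt n(\lambda-z)},
$$
where $\lambda$ runs over the eigenvalues of $p(H)$. We write $\Gin(\rho)$ for the \emph{Ginibre process} of intensity $\rho$, the determinantal process with kernel $\rho\exp\big(\pi\rho(w\bar w'-|w|^2/2-|w'|^2/2)\big)$. Convergence of point processes always means convergence in distribution for the vague topology.

We call $p$ \emph{composite} if $p=h(q)$ for a noncommutative polynomial $q$ and a one-variable polynomial $h$ of degree at least $2$. We call $p$ \emph{reciprocal} if
$$
p(X_1,\dots,X_g)\quad\text{and}\quad p(\omega_1X_1^\top,\dots,\omega_gX_g^\top)
$$
have the same characteristic polynomial for all square matrices $X_j$. An example is the complex symmetric matrix $H_1+iH_2$ with $\omega_1=\omega_2=1$. Suppose instead that $p$ is a polynomial in linear forms $\ell_i(X)$, and that all the $\ell_i(X)$ and $\ell_i(\omega X)$ are linearly independent. Then the two matrices above vary independently, and $p$ is not reciprocal. This covers \emph{every} nonconstant polynomial in complex Wigner matrices, in complex i.i.d.\ matrices with $\dE X_{ab}^2=0$ and their adjoints, and in arbitrary i.i.d.\ matrices without adjoints.

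Finally, a subset of $\dC\simeq\dR^2$ is \emph{thin} if it is closed, semi-algebraic and of dimension at most one. It is then a finite union of points and algebraic arcs.

The only exactly solvable model that we use is the following one, due to Krishnapur \cite{K}.

\begin{lem}[Spherical ensemble]\label{le:sph}
Let $\mathbb G,\mathbb G'$ be independent $N\times N$ complex Ginibre matrices. The zeros of $\det(\mathbb G+z\mathbb G')$ are determinantal with kernel
$$
\frac N\pi\,\frac{(1+z\bar z')^{N-1}}{\big((1+|z|^2)(1+|z'|^2)\big)^{(N+1)/2}}.
$$
In particular, after multiplication by $\sqrt N$ they converge to $\Gin(1/\pi)$.
\end{lem}

Our main result is that this local limit is universal.

\begin{thm}[Universality of the local spectrum]\label{th:main}
Let $p$ be non-composite. There is a thin set $\Sigma$ with the following properties.
\begin{itemize}
\item[(i)] Outside $\Sigma$, the measure $\mu_p$ has a real-analytic density $f_p$, which is positive on $\supp\mu_p\setminus\Sigma$. There is a straight line $D$ such that $\mu_p(\Sigma\setminus D)=0$.
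\item[(ii)] If $p$ is not reciprocal, then for every Wigner family and every $z\in\supp\mu_p\setminus\Sigma$, the process $\Pi_n(p,z)$ converges to $\Gin(f_p(z))$.
\end{itemize}
\end{thm}

Every $p$ can be written $h(q)$ with $q$ non-composite, and the same proof gives the limit in general.

\begin{cor}[Composite polynomials]\label{cor:comp}
Let $p=h(q)$ be non-reciprocal, with $q$ non-composite. For $z$ outside a thin set, $\Pi_n(p,z)$ converges to the union of independent processes $\Gin\big(f_q(\zeta)/|h'(\zeta)|^2\big)$, one for each $\zeta\in\supp\mu_q$ with $h(\zeta)=z$.
\end{cor}

Both statements come from a result on linear pencils. A \emph{pencil} of size $d$ is a tuple $A=(A_0,\dots,A_g)$ of $d\times d$ matrices. We put $H_0=I$, $x_0=1$, $\omega_0=1$ and
$$
A(H)=\sum_{j=0}^gA_j\otimes H_j,\qquad U(A)=(\Tr\otimes\tau)\log\big(A(x)A(x)^*\big).
$$
The pencils $A^*=(A_j^*)$, $\bar A=(\omega_j\bar A_j)$ and $A^\top=(\omega_jA_j^\top)$ give the adjoint, the conjugate and the transpose of $A(H)$. A \emph{morphism} from $A$ to $A'$ is a pair of matrices with $\alpha A_j=A'_j\beta$ for all $j\geq0$. A list of pencils is \emph{simple} if the morphisms from a member to itself are the multiples of $(I,I)$, and there is no nonzero morphism between two different members. Set
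$$
\bA_j=\begin{pmatrix}0&A_j\\A_j^*&0\end{pmatrix},\qquad J=\begin{pmatrix}I&0\\0&-I\end{pmatrix},\qquad \cV(X)=\sum_{j=1}^g\bA_jX\bA_j .
$$
We say that $A$ is a \emph{bulk} pencil if there is a matrix $M$ such that
\begin{equation}\label{eq:bulk}
M^{-1}=i\bA_0+\cV(M),\qquad \Re M>0,\qquad M^*=JMJ,\qquad \Tr JM=0,
\end{equation}
where $\Re M=(M+M^*)/2$.

\begin{thm}[Universality for pencils]\label{th:pencil}
Let $A^1(z),\dots,A^k(z)$ be pencils which are holomorphic in $z$ near $0$. Assume that, at $z=0$, each $A^s$ is a bulk pencil and the list of the $4k$ pencils $A^s,(A^s)^*,\bar A^s,(A^s)^\top$ is simple. Then $U(A^s(z))$ is real-analytic near $0$. If moreover
$$
\rho_s=\frac1\pi\,\partial_z\partial_{\bar z}U(A^s(z))\big|_{z=0}>0\qquad(1\le s\le k),
$$
then, for every Wigner family, the zeros of $w\mapsto\prod_s\det A^s(w/\sqrt n)(H)$ converge to the union of independent processes $\Gin(\rho_s)$.
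\end{thm}

For instance, let $X,X'$ be independent i.i.d.\ matrices. The pencil $X'-(z_0+z)X$ has size $1$, with $M=(1+|z_0|^2)^{-1/2}I$. Theorem \ref{th:pencil} then gives a microscopic form of the spherical law, at every $z_0$ if $\dE X_{ab}^2=\dE X_{ab}'^2=0$ and at every non-real $z_0$ if the entries are real.

The spherical law, and the universality of the limit spectral measure for sums and products, were proved by Bordenave \cite{B}. Convergence to the Brown measure was later obtained for quadratic and then general polynomials in Ginibre matrices \cite{CGH,H1}, for polynomials in GUE matrices \cite{CKMYZ}, and for entries with a bounded density \cite{H2}. Absolute continuity of $\mu_p$ is proved in \cite{CKMYZ} for polynomials in circular variables without adjoints. At the microscopic scale, bulk universality was known for particular models. These include one i.i.d.\ matrix \cite{TV,MO,DY}, deformed Ginibre matrices \cite{ASS}, and products of matrices that are gaussian or match four gaussian moments \cite{AB,KOV}. The closest work is that of Guionnet, Huang and Wang \cite{GHW}. They prove bulk universality for non-composite \emph{self-adjoint} polynomials in Wigner matrices, using the characterization of the sine process by loop equations \cite{BH}. Theorem \ref{th:main} is the non-hermitian counterpart. We make no claim on the local statistics at points of $\Sigma$, or for reciprocal polynomials, where other limits are expected \cite{HKKU}.

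The proof uses no characterization of the limit. We join the given model to the spherical ensemble by a path, and show that the derivative of the characteristic function of a linear statistic tends to $0$ along it. This derivative is a priori of order $n$. We write it, by an algebraic identity, as a combination of Schwinger--Dyson equations and of one further term, whose coefficient is the derivative of the density. That term is removed by rescaling $z$. The bookkeeping is a rigorous form of the replica method of physics (see \cite{NK}), and the use of a change of variables along a path is inspired by the transport method \cite{BFG}. As in \cite{GHW}, a weak form of quantum unique ergodicity is an input.

\section{Proof of Theorem \ref{th:pencil}}

\subsection{The Dyson equation}

Let $A$ be a pencil and $\eta>0$. By \cite{HRS}, the matrix $M(\eta)=(\mathrm{id}\otimes\tau)(\eta+i\sum_j\bA_j\otimes x_j)^{-1}$ is the only solution with positive real part of
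\begin{equation}\label{eq:dyson}
\cF(X):=\eta+i\bA_0+\cV(X)-X^{-1}=0 .
\end{equation}
It satisfies the last two conditions of \eqref{eq:bulk}. The map $\cF$ is the gradient of
$$
\Lambda(X)=\Tr\big((\eta+i\bA_0)X+\tfrac12X\cV(X)-I\big)-\log\det X ,
$$
and
\begin{equation}\label{eq:pot}
(\Tr\otimes\tau)\log\big(\eta^2+A(x)A(x)^*\big)=\Lambda(M(\eta)).
\end{equation}
Indeed, both sides have derivative $\Tr M(\eta)$ and equal $2d\log\eta+o(1)$ at infinity (see also \cite[Theorem 3.1]{Ka}).

For a bulk pencil we put $Y=\Re M$ and $\Gamma=\Re M^{-1}$. These are the block diagonal parts of $M$ and $M^{-1}$, and
\begin{equation}\label{eq:YG}
\Gamma=\cV(Y),\qquad Y=M\Gamma M^*=M^*\Gamma M .
\end{equation}
Given several bulk pencils, we use the same letters $\bA_j,J,M,Y,\Gamma$ for the direct sums. We write $1_s$ for the projection on the $s$-th summand. Each summand has a first and a second \emph{half}. The projection on a half $\nu$ is $1_\nu$, the other half of the same summand is $\nu'$, and $Y_\nu=Y1_\nu$. The matrix $\sS$ exchanges the two halves of each summand.

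\begin{lem}[Zero modes]\label{le:zero}
Consider bulk pencils which, together with their adjoints, form a simple list. The fixed points of $\cT(X)=M\cV(X)M^*$ are spanned by the $Y1_s$. The kernel of $\cL(X)=X+M\cV(X)M$ is spanned by the $YJ1_s$.
\end{lem}

\begin{proof}
Put $B_j=M\bA_j$. By \eqref{eq:YG}, $\cT(Y1_s)=Y1_s$ and $\sum_{j\ge1}B_j^*\Gamma B_j=\Gamma$. If $\cT(XY)=XY$, expanding the squares gives
$$
\sum_{j\ge1}\big\|\Gamma^{1/2}(B_jX-XB_j)Y^{1/2}\big\|_{\rm HS}^2=(1-1-1+1)\Tr(\Gamma XYX^*)=0 .
$$
So $X$ commutes with $B_1,\dots,B_g$, and with $iB_0=I-\sum_{j\ge1}B_j^2$. Hence $\bA_jX=X'\bA_j$ for all $j\geq 0$, where $X'=M^{-1}XM$. The pencil $(\sS\bA_j)_j$ is the direct sum of the members of the simple list. Therefore $X=\sS X'\sS=\sum_\nu c_\nu1_\nu$ for some scalars $c_\nu$. The diagonal blocks of $XM=MX'$ give $c_\nu=c_{\nu'}$, which proves the first claim. The second follows from $\cL(XJ)=(X-\cT(X))J$.
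\end{proof}

\begin{lem}[Stability]\label{le:stab}
Let $A(z)$ be holomorphic, with $A(0)$ a bulk pencil and $A(0),A(0)^*$ a simple list. Replace $z,\bar z$ in $\bA_j$ by independent variables $\zeta,\tilde\zeta$. For $(\zeta,\tilde\zeta,\eta)$ near $0$, equation \eqref{eq:dyson} has a holomorphic solution $\wh M(\zeta,\tilde\zeta,\eta)$ with $\wh M(0)=M$, and
$$
\|X-\wh M\|\le C\|\cF(X)\|\qquad\text{for all $X$ near $M$ with }\Tr JX=0.
$$
For $\eta>0$, $\wh M(z,\bar z,\eta)$ is the matrix $M(\eta)$ of the pencil $A(z)$.
\end{lem}

\begin{proof}
At the base point the differential of $\cF$ is $X\mapsto M^{-1}\cL(X)M^{-1}$. It is symmetric for the trace pairing and has kernel $\dC YJ$. Since $\Tr(J\,YJ)>0$, the map $(X,\lambda)\mapsto\cF(X)-\lambda J$ has an invertible differential on $\{\Tr JX=0\}\times\dC$. The implicit function theorem gives a holomorphic zero $(\wh M,\lambda)$. As $J$ anticommutes with every $\bA_j$,
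$$
\Tr\big((JX+XJ)\cF(X)\big)=2\eta\Tr JX
$$
for all $X$. Thus $\lambda\Tr\wh M=0$, and $\lambda=0$. The inequality follows from the inverse function theorem, and the last claim from $\Re\wh M>0$.
\end{proof}

By \eqref{eq:pot}, $U(A(z))=\Lambda(\wh M(z,\bar z,0))$, which is real-analytic. It also depends smoothly on any further smooth parameter.

\subsection{Resolvent estimates}

We now work under the assumptions of Theorem \ref{th:pencil}. We add to the list the conjugate pencils $A^{k+s}(z)=\overline{A^s(z)}$. At $z=0$ they are bulk pencils, with transposed $M$. Let $\bA_j(z)$, of size $m$, be the direct sum over $1\le s\le 2k$, and put
$$
\bH(z)=\sum_{j=0}^g\bA_j(z)\otimes H_j,\qquad G(z,\eta)=(\eta+i\bH(z))^{-1},\qquad \uG=\frac1n\sum_{a=1}^nG_{aa},
$$
where $G_{ab}\in M_m(\dC)$. The matrix $\bH(z)$ is the direct sum of a hermitian matrix and its conjugate. After a fixed unitary change of basis of $\dC^m$ it is therefore real symmetric. Transposes will refer to this real basis. Thus $\bA_j^\top=\omega_j\bA_j$, the matrices $G$, $Y$, $\sS$ are symmetric, and transposition exchanges the summands $s$ and $k+s$.

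An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-C})$ for every $C$. We write $\xi\prec u$ if $|\xi|\le n^\gamma u$ w.o.p.\ for every $\gamma>0$. All estimates below are uniform for $|z|\le C/\sqrt n$ and for Wigner families with given moment bounds. They are also uniform over compact continuous families of pencils satisfying our assumptions.

\begin{thm}[Strong convergence, \cite{BBvH,BvH}]\label{th:strong}
Let $B_0,\dots,B_g$ be hermitian matrices of fixed size and bounded norm, possibly depending on $n$. W.o.p., the spectrum of $\sum B_j\otimes H_j$ lies within distance $n^{-1/7}$ of the spectrum of $\sum B_j\otimes x_j$.
\end{thm}

This is the spectral inclusion of these papers for sums of independent matrices. One discards the diagonal and truncates the $h_{ab}$ at $n^{\gamma}$. Their parameters are then $\sigma=O(1)$, $v,\sigma_*=O(n^{-1/2})$ and $R=O(n^{\gamma-1/2})$, and their error is $n^{-1/6+O(\gamma)}$.

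The next lemma is proved by the usual argument, see \cite{EY,AEKN}.

\begin{lem}[Weak local law]\label{le:local}
There is $\eta_0>0$ such that, for any $\gamma>0$ and $n^{-1+\gamma}\le\eta\le\eta_0$, we have $\|G_{aa}(z,\eta)-\wh M(z,\bar z,\eta)\|\prec(n\eta)^{-1/2}$.
\end{lem}

\begin{proof}
We treat one summand. Let $G^{(a)}$ be the resolvent with the index $a$ removed. The Schur complement formula reads
$$
G_{aa}^{-1}=\eta+i\bH_{aa}+\sum_{b,b'\ne a}\bH_{ab}G^{(a)}_{bb'}\bH_{b'a}.
$$
Since $G-G^{(a)}$ has bounded rank, $\|\uG-\uG^{(a)}\|\le C/(n\eta)$. Also $\|G^{(a)}\|^2_{\rm HS}=\eta^{-1}\Re\Tr G^{(a)}$. Fix a small $r_0>0$. On the event $\|\uG-\wh M\|\le r_0$, the large deviation bound for quadratic forms in independent variables gives
$$
\big\|G_{aa}-(\eta+i\bA_0+\cV(\uG))^{-1}\big\|\prec(n\eta)^{-1/2}.
$$
Averaging over $a$ yields $\|\cF(\uG)\|\prec(n\eta)^{-1/2}$. We have exactly $\Tr J\uG=0$, since $LL^*$ and $L^*L$ have the same eigenvalues for any square matrix $L$. By Lemma \ref{le:stab}, the claimed bound holds on this event.

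At $\eta=\eta_0$ the event holds w.o.p., by asymptotic freeness and Azuma's inequality. We conclude by decreasing $\eta$ in steps of size $n^{-3}$.
\end{proof}

We call $t\in M_m(\dC)$ \emph{regular} if $\Tr(tY_\nu)=0$ for every half $\nu$. Then $t^*$ and $t^\top$ are regular too. We identify $t$ with $t\otimes I$, and set
$$
c=1/120,\qquad\delta=n^{-4c},\qquad \Omega_z=(I+\delta^{-4}\bH(z)^2)^{1/2}.
$$

\begin{lem}[Quantum unique ergodicity]\label{le:que}
If $t$ is regular, then w.o.p.\ $\|\Omega_z^{-1}t\,\Omega_{z'}^{-1}\|\le C\delta\|t\|$.
\end{lem}

\begin{proof}
We may assume that $t=t^*$ and $\|t\|\le1$. W.o.p.\ $\|\bH(z)-\bH(0)\|\le Cn^{-1/2}$, so we may also take $z=z'=0$.

We first consider $\bh=\sum_j\bA_j\otimes x_j$. Write $x_j=l_j+l_j^*$ with creation operators on the full Fock space, so that $l_i^*l_j=\delta_{ij}$. Put $V=\sum_{j\ge1}\bA_j\otimes l_j$. Then $V^*XV=\cV(X)$. Both $N=M$ and $N=-M^*$ satisfy $N^{-1}=i\bA_0+\cV(N)$, and hence
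$$
i\bh=(I+iV^*N)(N^{-1}+iV).
$$
Let $\xi$ be a unit vector, $\varrho=\|\bh\xi\|$ and $\xi_N=\frac12\Gamma^{-1}(N^{-1}+iV)\xi$. Then $\xi=\xi_M-\xi_{-M^*}$. By \eqref{eq:YG}, $W=i\Gamma^{1/2}N^*V\Gamma^{-1/2}$ is an isometry. The factorization shows that $v=\Gamma^{1/2}\xi_N$ satisfies $\|v-W^*v\|=O(\varrho)$. Therefore $\|v-Wv\|^2=2\Re(v,v-W^*v)=O(\varrho)$, that is, $\xi_N=iN^*V\xi_N+O(\varrho^{1/2})$.

It follows that $J\xi_M$ and $\xi_{-M^*}$ both solve $v=-iMVv+O(\varrho^{1/2})$. For two such solutions $v,v'$, the $m\times m$ matrix of scalar products of their components is fixed by $\cT$ up to $O(\varrho^{1/2})$. By Lemma \ref{le:zero}, the Gram matrix of the components of $\xi$ is thus within $O(\varrho^{1/2})$ of the span of the $Y_\nu$. We obtain, with $C_1\geq3$,
$$
|(\xi,t\xi)|\le C\varrho^{1/2}\le\delta+C_1\delta^{-3}\varrho^2 .
$$

Let $T=\delta^3(2\delta\pm t)/C_1$. Then $\bh^2+T\ge\delta^4/C_1$. For $0\le u\le1$, the operator $\left(\begin{smallmatrix}T+u&\bh\\ \bh&-I\end{smallmatrix}\right)$ therefore has an inverse of norm $O(\delta^{-4})=o(n^{1/7})$. We apply Theorem \ref{th:strong} on a fine grid of values of $u$. W.o.p., $\bH^2+T+u$ is invertible for all $u\in[0,1]$. It is positive at $u=1$, hence at $u=0$. This gives $\pm t\le C\delta\,\Omega_0^2$.
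\end{proof}

From now on
$$
\eta=n^{-1-\varepsilon},
$$
where $\varepsilon>0$ is a small constant to be chosen last. We write $\Oe(u)$ for a quantity bounded w.o.p.\ by $n^{C\varepsilon}u$, where $C$ does not depend on $\varepsilon$.

\begin{lem}[Products of resolvents]\label{le:chain}
Let $G=G(z,\eta)$ and $G_i=G(z_i,\eta)$, and let $t,t_i$ be bounded.
\begin{itemize}
\item[(i)] $G_{ab}=\Oe(1)$.
\item[(ii)] If $l$ of the matrices $t_1,\dots,t_j$ are regular, then $n^{-j}(G_0t_1G_1\cdots t_jG_j)_{ab}=\Oe(n^{-cl})$. If $j\ge2$, the same bound holds for $n^{-j}\Tr(t_1G_1\cdots t_jG_j)$.
\item[(iii)] If $t$ is regular, then $\Tr t(\uG-M)=\Oe(n^{-c})$.
\end{itemize}
\end{lem}

\begin{proof}
The matrix $\eta'\Re G_{aa}(z,\eta')$ increases with $\eta'$. By Lemma \ref{le:local}, $\Re G_{aa}(z,\eta')=\Oe(1)$ for all $\eta'\ge\eta$. The rows and columns of $G(z,\eta')$ thus have squared norm $\Oe(1/\eta')$. Integrating $\partial_{\eta'}G=-G^2$ over $[\eta,1]$ gives (i).

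It also follows that the rows and columns of $\Omega_zG$ and $\Omega_zG\Omega_z$ have norm $\Oe(\sqrt n)$. These matrices have Hilbert--Schmidt norm $\Oe(n)$. To get (ii), insert $\Omega\Omega^{-1}$ on both sides of each $t_i$ and use Lemma \ref{le:que}.

For (iii), let $\eta_1=n^{-1+2c}$ and $G'=G(z,\eta_1)$. The same argument gives
$$
\Tr t(\uG-\uG')=(\eta_1-\eta)\,n^{-1}\Tr(tGG')=\Oe(n\eta_1\delta)=\Oe(n^{-2c}).
$$
Finally $\|\uG'-M\|\prec n^{-c}$ by Lemma \ref{le:local}.
\end{proof}

We shall use the cumulant expansion \cite{KKP} with respect to one vector $h_{ab}$, stopped after the fourth cumulants. The functions to which we apply it have derivatives in the variables $H_j(a,b)$ that are bounded by polynomials in $\max\|G_{a'b'}\|$. By a resolvent expansion, Lemma \ref{le:chain}(i) persists when $h_{ab}$ is replaced by any value of norm at most $n^\varepsilon$. On exceptional events we use $\|G\|\le1/\eta$. The remainder is therefore $\Oe(n^{-5/2})$ for each pair $(a,b)$.

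\begin{lem}[Small singular values]\label{le:wegner}
For $\varepsilon$ small enough, $\dE(\Tr\uG)^2\le C$.
\end{lem}

\begin{proof}
We work in the $s$-th summand, of size $2d$. The cumulant expansion of $\dE\Tr(\eta+i\bH)G$ gives
$$
2d=\dE\Tr\big((i\bA_0+\cV(\uG))\uG\big)+\sum_{j\geq1}\frac{\omega_j}{n^2}\sum_{a,b}\dE\Tr(\bA_jG_{ba})^2+\Oe(n^{-1/2}).
$$
Write one of the two factors $G_{ba}$ as the transpose of $G_{ab}$ in the conjugate summand. The middle term becomes a combination of terms $n^{-2}\dE\Tr(t_1Gt_2G)$ in which $t_1,t_2$ connect different summands. Such matrices are regular, so this term is $\Oe(n^{-c})$.

Put $y=\Tr\uG/\Tr Y>0$. Lemma \ref{le:chain}(iii) and $\Tr J\uG=0$ give $\uG=M+(y-1)Y+\Oe(n^{-c})$. Now
$$
\Tr\big((M^{-1}+(y-1)\Gamma)(M+(y-1)Y)\big)=2d+(y^2-1)\Tr\Gamma Y .
$$
Hence $\dE y^2=1+\Oe(n^{-c})$.
\end{proof}

\subsection{Replicas with complex multiplicities}

Let $L(z)=\bigoplus_{s\le k}A^s(z)(H)$. Fix a real function $\chi\in C_c^\infty(\dC)$, let $\Delta=4\partial\bar\partial$, and set
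$$
v_n(w)=\log\det\big(\eta^2+(LL^*)(w/\sqrt n)\big),\qquad d\theta=-\frac{i}{4\pi}\Delta\chi(w)\,d^2w,\qquad\Phi=\exp\Big(-\int v_n\,d\theta\Big).
$$
Then $|\Phi|=1$. With $\eta=0$, $\Phi$ would be $\exp(i\sum\chi(w))$, summed over the zeros of $\det L(w/\sqrt n)$. Note that
\begin{equation}\label{eq:mom}
\int w^j\,d\theta=\int\bar w^j\,d\theta=0\qquad(j\ge0).
\end{equation}

Suppose for a moment that $\theta=\delta_{w_1}+\dots+\delta_{w_r}$ instead, and put $\mathbf w=\diag(w_l)$. Let $\phi=(\phi_1,\dots,\phi_n)$ with $\phi_a\in\dR^m\otimes\dR^r$. We let $\bA_j$ and $\bH$ act on the $l$-th copy of $\dR^m$ through their values at $z=w_l/\sqrt n$. Then $\Phi$ is, up to a constant, the total mass of the weight
$$
\exp\big(-\tfrac12\phi^\top(\eta+i\bH)\phi\big)\,d\phi .
$$
Put $Q=\frac1n\sum_a\phi_a\phi_a^\top$. A \emph{word} is a product of a bounded number of matrices of the form $Q$, $\phi_a\phi_b^\top$ or $t\otimes\varphi(\mathbf w)$, with $t$ bounded and $\varphi$ bounded and continuous. A \emph{monomial} is a product of a bounded number of traces of words. It is \emph{odd} if some $\phi_a$ occurs an odd number of times outside the factors $Q$.

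Let $[W]$ be the mean of a monomial $W$ for the normalized weight. By Wick's formula, $[W]$ is a sum over pairings of products of entries of the matrices $G(w_l/\sqrt n,\eta)$. For each pairing the indices $l$ form closed loops, and each loop is summed freely over $1\le l\le r$. Such a sum is an integral against $\theta$. So $[W]$ is a polynomial in $\theta$, and \emph{we define $[W]$ for every complex measure $\theta$ by this polynomial}.

A polynomial identity in $\theta$ which holds for all finite sums of Dirac masses holds for their complex combinations, and then for all $\theta$ by approximation. This shows that $[W]$ is well defined. It also extends the two elementary identities
\begin{align}
\partial\big(\Phi[W]\big)&=-\tfrac i2\,\Phi\,\big[W\,\phi^\top(\partial\bH)\phi\big],\label{eq:W1}\\
\big[\Theta^\top((\eta+i\bH)\phi)_a\big]&=[\dv_{\phi_a}\Theta].\label{eq:W2}
\end{align}
Here $\partial$ is the derivative in any parameter of $\bH$, and \eqref{eq:W1} is polynomial after division by $\Phi$. The vector $\Theta$ is a monomial times a word times some $\phi_b$. We now return to our measure $\theta$ and write
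$$
\ang W=\dE\big(\Phi[W]\big).
$$

Let $\Tr_m$ be the partial trace over $\dC^m$. Define
\begin{gather*}
P_\nu=\frac{\Tr_m(1_\nu Q)}{\Tr Y_\nu},\qquad Q^\circ=Q-M-\sum_\nu Y_\nu\otimes(P_\nu-I),\\
N=i\bA_0+\sum_{j\ge1}\bA_jQ\bA_j,\qquad E=QN-I .
\end{gather*}

\begin{lem}[A priori bound]\label{le:apriori}
If a monomial $W$ contains $l\ge0$ factors $Q^\circ$, then $\ang W=\Oe(n^{-cl})$.
\end{lem}

\begin{proof}
Each $r\times r$ block of $Q$ has the form $\Tr_m(tQ)$. Each block of $Q^\circ$ has the form $\Tr_mt(Q-M)$ with $t$ regular. Fix a pairing and the values of the loop variables. The contraction is a product of expressions as in Lemma \ref{le:chain}(i)--(ii), with matrices $t$ or $t^\top$, and of factors $\Tr t\uG$ which come from a $Q$ paired with itself. For a factor $Q^\circ$, this self-pairing combines with the constant $-\Tr tM$, and Lemma \ref{le:chain}(iii) applies.
\end{proof}

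\begin{lem}[Schwinger--Dyson equations]\label{le:SD}
Let $W$ be a monomial and $\Xi$ a word.
\begin{itemize}
\item[(i)] $\ang{W\Tr(\Xi E)}=\Oe(1/n)$.
\item[(ii)] Up to $\Oe(1/n)$, $\ang W$ is unchanged if the vectors $\phi_a$ occurring outside the factors $Q$ are integrated out as independent centered gaussian vectors of covariance $Q$.
\end{itemize}
\end{lem}

\begin{proof}
Multiply \eqref{eq:W2} by $\Phi$, take the expectation, and expand each factor $H_j(a,b)$ in cumulants. By \eqref{eq:W1}, for $a\neq b$, a derivative in $H_j(a,b)$ inserts $-i\phi_a^\top\bA_j\phi_b=-i\omega_j\phi_b^\top\bA_j\phi_a$. Since $\dE H_j(a,b)H_{j'}(a,b)=\omega_j\delta_{jj'}/n$, we find
\begin{equation}\label{eq:SD}
\ang{\Theta^\top(\eta+N)\phi_a}=\ang{\dv_{\phi_a}\Theta}+n^{-1/2}\mathcal R+\Oe(1/n).
\end{equation}
The term $\mathcal R$ comes from the third cumulants. It is an average over $b$, with bounded coefficients, of terms $\ang{W'}$ in which $\phi_b$ occurs three times. So each $W'$ is odd, and for the moment $\mathcal R=\Oe(1)$. In the divergence, a derivative falling on a factor $Q$ contributes $\Oe(1/n)$.

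Take $\Theta=W\Xi\phi_a$ and average over $a$. This gives (i) with error $\Oe(n^{-1/2})$. Next use $\phi_a=QN\phi_a-E\phi_a$, part (i), and \eqref{eq:SD} for $Q\Theta$. With the same error,
$$
\ang{\Theta^\top\phi_a}=\ang{\dv_{\phi_a}(Q\Theta)},
$$
where $Q$ is not differentiated. This is gaussian integration by parts with covariance $Q$. Iterating it gives (ii) with error $\Oe(n^{-1/2})$.

In particular $\ang{W'}=\Oe(n^{-1/2})$ for every odd monomial. Thus $\mathcal R=\Oe(n^{-1/2})$, and repeating the argument gives the stated errors.
\end{proof}

\subsection{A normal form}

Let $\cB$ be the algebra of $m\times m$ matrices which commute with every $1_\nu$. Put $\mathbf z=\mathbf w/\sqrt n$. Let $Z$ act on the two halves of the $s$-th summand as $(\bar{\mathbf z},\mathbf z)$ if $s\le k$, and as $(\mathbf z,\bar{\mathbf z})$ if $s>k$. Then $\sS\bA_j$ is a holomorphic function of $Z$ with coefficients in $\cB$.

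Let $\cA$ be the algebra of matrix-valued functions of $(Q,\mathbf z)$, for all $r$ at once, generated by $\cB$, the holomorphic functions of $Z$, and $R=Q\sS$. It does not depend on $n$. It is stable under $\Xi\mapsto\sS\Xi^\top\sS$, which fixes $R$ and $Z$. It contains $Q\bA_j=R\,\sS\bA_j$, and hence $E$. It also contains
$$
P=\Big(\sum_\nu1_\nu\otimes P_\nu\Big)\sS\qquad\text{and}\qquad R^\circ=Q^\circ\sS=R-(M-Y)\sS-YP .
$$
Indeed, $(\Tr Y_\nu)1_\nu P=\sum e_{\alpha\beta}R\,(\sS e_{\beta\alpha}\sS)$, summed over the matrix units of the half $\nu$. Note that $Pb=(\sS b\sS)P$ for $b\in\cB$. We write $(\cdot)$ for two-sided ideals of $\cA$, and $\cJ=(R^\circ,Z)$.

Modulo $\cJ$, we may compute $E$ by substituting $M-Y+\sum Y_\nu\otimes P_\nu$ for $Q$. Then $N$ becomes $M^{-1}-\Gamma+\sum\Gamma1_\nu\otimes P_{\nu'}$, and $1_\nu E1_\nu$ becomes $Y_\nu\Gamma\otimes(P_\nu P_{\nu'}-I)$. Therefore
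\begin{equation}\label{eq:first}
P^2-I\in(E)+\cJ,\qquad\text{and so}\qquad \cA=\cB+\cB P+(E)+\cJ .
\end{equation}

\begin{lem}[Traces are negligible]\label{le:null}
For $\Xi\in\cA$ and any monomial $W$, we have $\ang{W\Tr\Xi}=\Oe(n^{-c})$. For $\varepsilon$ small enough, we also have $|\ang{\Tr(\Xi\sS)}|\le C$.
\end{lem}

\begin{proof}
By Lemmas \ref{le:apriori} and \ref{le:SD}(i), elements of $(E)+\cJ$ contribute $\Oe(n^{-c})$ in both cases. For $b\in\cB$ we have $\Tr(bP)=\Tr(b\sS)=0$. The trace of $b\otimes I_r$ is a multiple of $\int d\theta=0$. Finally, $[\Tr(bP\sS)]$ is a combination of the integrals $\int\Tr(1_\nu\uG)\,d\theta$, and Lemma \ref{le:wegner} applies.
\end{proof}

The next lemma is the central step. Let the pencils depend smoothly on a parameter $u$ in a compact interval, and satisfy the assumptions of Theorem \ref{th:pencil} for every $u$, with $M$ smooth in $u$. Dots denote derivatives in $u$. The coefficients of elements of $\cA$ are now continuous functions of $u$.

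\begin{lem}[Normal form]\label{le:normal}
Assume that the $\rho_s$ do not depend on $u$. For every integer $K\ge3$,
$$
F:=iQ\dot\bA_0+\sum_{j\ge1}Q\dot\bA_jQ\bA_j\ \in\ \cB+\cB Z+\cB Z^2+(Z)^3+\cJ^K+(E)+[\cA,\cA],
$$
where $[\cA,\cA]$ is the linear span of the commutators.
\end{lem}

\begin{proof}
We work in the quotient $\cA'=\cA/((E)+\cJ^K)$, where $\cJ$ is nilpotent.

\emph{Step 1: matrix units.} By \eqref{eq:first}, $P$ is invertible in $\cA'$. Let $1_+$ be the projection on all first halves, and set
$$
\sT=1_+P+(I-1_+)P^{-1}.
$$
Then $\sT^2=I$, $\sT b\sT=\sS b\sS$ for $b\in\cB$, $1_+P\sT=1_+$, and $\sT\equiv P$ modulo $\cJ$. Hence $\sS\mapsto\sT$ defines a unital homomorphism from $\cB+\cB\sS=\bigoplus_sM_{2d_s}(\dC)$ to $\cA'$, where $d_s$ is the size of $A^s$. With these matrix units, every element of $\cA'$ is an $m\times m$ matrix. Its entries in the block $(s,s')$ lie in $e_s\cA'e_{s'}$, where $e_s$ is a fixed diagonal matrix unit of the summand $s$.

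Since $Z$ commutes with $\cB$, its $s$-th block is $\diag(\tilde\zeta_sI,\zeta_sI)$, for two elements $\zeta_s,\tilde\zeta_s$ which need not commute. Put $\wh Q=R\sT$ and $\wh\bA_j=\sT\,(\sS\bA_j)$. Then $Q\bA_j=\wh Q\wh\bA_j$, and similarly for $\dot\bA_j$. The $s$-th block of $\wh\bA_j$ is the matrix $\bA_j$ of Lemma \ref{le:stab}, evaluated at $(\zeta_s,\tilde\zeta_s)$. (For $s>k$ the holomorphic parameter of the pencil is $\bar z$.)

\emph{Step 2: solving the Dyson equation in $\cA'$.} We have $\wh Q=M+X$ with $X\in\cJ$. The relation $1_+P\sT=1_+$ says that the diagonal entries of $X$ sum to zero in the first half of each summand. The relation $E=0$ reads
$$
i\wh Q\wh\bA_0+\sum_{j\ge1}(\wh Q\wh\bA_j)^2=I .
$$
Expand it in $X$, $\zeta_s$ and $\tilde\zeta_s$. The constant terms cancel by \eqref{eq:bulk}, and the term linear in $X$ alone is $\cL(X)M^{-1}$. By Lemma \ref{le:zero}, $\cL$ is injective on the matrices satisfying the above trace conditions. Choose a left inverse there which preserves the blocks $(s,s')$ and is continuous in $u$. We obtain an equation $X=\Psi(X)$, in which every term of $\Psi$ either contains some $\zeta_s$ or $\tilde\zeta_s$, or is quadratic in $X$.

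Let $X_0=0$ and $X_{l+1}=\Psi(X_l)$. By induction $X-X_l\in\cJ^{l+1}$, so $X=X_K$. Thus $X$ is block diagonal, and the entries of its $s$-th block are noncommutative polynomials in $\zeta_s,\tilde\zeta_s$. The same is then true of $F$. Modulo commutators, a matrix equals the sum of its diagonal entries. Hence $F\equiv\sum_sF_s(\zeta_s,\tilde\zeta_s)$ for some noncommutative polynomials $F_s$.

\emph{Step 3: the mixed term.} Monomials of degree at least three lie in $(Z)^3$. Modulo commutators, $\zeta_s^j$ and $\tilde\zeta_s^j$ lie in $\cB Z^j$, and $\zeta_s\tilde\zeta_s\equiv\tilde\zeta_s\zeta_s$. It remains to show that the coefficient of $\zeta\tilde\zeta$ in $F_s(\zeta,\tilde\zeta)$ vanishes when the variables commute.

Take the solution $\wh M(\zeta,\tilde\zeta,0)$ of Lemma \ref{le:stab} for the summand $s$. At $\eta=0$, the function $\Lambda$ is invariant under $X\mapsto e^{\lambda J}Xe^{\lambda J}$. By such a change, with $\lambda$ holomorphic in $(\zeta,\tilde\zeta)$, we may assume that $\wh M-M$ satisfies the trace condition of Step 2. It then solves $X=\Psi(X)$, so its Taylor expansion below order $K$ is given by the same iteration. Consequently $F_s(\zeta,\tilde\zeta)$ agrees below order $K$ with
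$$
\Tr\Big(i\wh M\dot\bA_0+\sum_{j\ge1}\wh M\dot\bA_j\wh M\bA_j\Big)=\frac d{du}\Lambda(\wh M).
$$
The equality holds because $\wh M$ is a critical point of $\Lambda$. The coefficient of $\zeta\tilde\zeta$ in $\Lambda(\wh M)$ is $\pi\rho_s$, with $\rho_{k+s}=\rho_s$. So the coefficient in question is $\pi\dot\rho_s=0$.
\end{proof}

\subsection{Two replacement principles}

The \emph{gaussian family} consists of independent gaussian matrices $H_j$ with
$$
\dE H_j(a,b)H_j(a',b')=\tfrac1n(\delta_{ab'}\delta_{ba'}+\omega_j\delta_{aa'}\delta_{bb'}).
$$

\begin{lem}[Changing the entries]\label{le:entries}
When $H$ is replaced by the gaussian family, $\dE\Phi$ changes by $\Oe(n^{-c})$.
\end{lem}

\begin{proof}
Let $H'$ be an independent gaussian family. For $0\le u\le\pi/2$, $H\cos u+H'\sin u$ is a Wigner family. Differentiate $\dE\Phi$ in $u$ and expand in cumulants. For $a<b$ the second cumulants cancel. By \eqref{eq:W1}, the derivative is $\Oe(n^{-1/2})$ plus a sum, with bounded coefficients, of the terms
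$$
n^{-l/2}\Big\langle\prod_{i=1}^l\phi_a^\top\bA_{j_i}\phi_b\Big\rangle ,
$$
where either $a<b$ and $l\in\{3,4\}$, or $a=b$ and $l=2$.

If $l=3$, the monomial is odd. By Lemma \ref{le:SD}(ii), these terms add up to $\Oe(n^2n^{-3/2}n^{-1})$. If $l$ is even, Lemma \ref{le:SD}(ii) replaces the monomial by a signed sum of nonempty products of traces $\Tr(Q\bA_jQ\bA_{j'}\cdots)$. These are traces of elements of $\cA$. By Lemma \ref{le:null}, the total contribution is $\Oe(n^{-c})$.
\end{proof}

\begin{lem}[Changing the pencils]\label{le:path}
Let $H$ be the gaussian family, and consider a path of pencils as in Lemma \ref{le:normal}. For $\varepsilon$ small enough, $\frac d{du}\dE\Phi\to0$ uniformly in $u$.
\end{lem}

\begin{proof}
By \eqref{eq:W1} and gaussian integration by parts, $\frac d{du}\dE\Phi=-\frac n2\ang{\Tr F}$. We apply Lemma \ref{le:normal} with $K=2/c$. Commutators have zero trace, and the terms in $\cB Z^j$ contribute nothing by \eqref{eq:mom}. By Lemma \ref{le:apriori}, the terms in $(Z)^3$ and $\cJ^K$ contribute $\Oe(n^{-3/2})$ to $\ang{\Tr F}$. We are left with $n\ang{\Tr(\Xi E)}$, for some $\Xi\in\cA$ which depends neither on $n$ nor on $\varepsilon$.

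For the gaussian family, \eqref{eq:SD} holds without error terms. Take $\Theta=\Xi\phi_a$ and sum over $a$. If $\Xi$ is a product of generators of $\cA$, this gives
$$
n\ang{\Tr(\Xi E)}=\sum_{\Xi=\Xi_1R\,\Xi_2}\big\langle\Tr\Xi_1\,\Tr(R\,\Xi_2)+\Tr(\sS\Xi_1^\top\sS\,\Xi_2R)\big\rangle-n\eta\,\ang{\Tr(\Xi R\sS)},
$$
where the sum runs over the occurrences of $R$ in $\Xi$. Every trace inside the sum is the trace of an element of $\cA$. By Lemma \ref{le:null}, the right-hand side is $\Oe(n^{-c})+O(n^{-\varepsilon})$.
\end{proof}

\subsection{End of proof of Theorem \ref{th:pencil}}

\emph{A path to the spherical ensemble.} Let $H$ be gaussian. We deform the $k$ pencils simultaneously and describe one of them, $A(z)$, of size $d$. Write
$$
M^{-1}=\begin{pmatrix}\Gamma_1&ib\\ib^*&\Gamma_2\end{pmatrix},\qquad Y=\diag(Y_1,Y_2),\qquad\kappa=\Tr\Gamma_1Y_1=\Tr\Gamma_2Y_2 .
$$
The two traces agree since both equal $d-i\Tr(bM_{21})$. Let $\mathbb G,\mathbb G'$ be $dn\times dn$ complex Ginibre matrices with entries of variance $1/n$, chosen independently for each pencil. Their $n\times n$ blocks are linear combinations of new members of the gaussian family. Put
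$$
\mathbb X(z)=\kappa^{-1/2}\,\Gamma_1^{1/2}(\mathbb G+z\mathbb G')\,\Gamma_2^{1/2}.
$$
The map $\cV$ of $\mathbb X(z)$ is $(1+|z|^2)\cV_0$, where
$$
\cV_0(X)=\kappa^{-1}\diag\big(\Gamma_1\Tr(\Gamma_2X_{22}),\ \Gamma_2\Tr(\Gamma_1X_{11})\big).
$$
Since $\cV_0(M)=\Gamma$, the matrix $M$ satisfies \eqref{eq:bulk} for $b+\mathbb X(0)$. It therefore does so at $z=0$ along the whole path
$$
\cos^2u\,A_0(z)+\sin^2u\;b+\cos u\sum_{j\ge1}A_j(z)\otimes H_j+\sin u\;\mathbb X(z),\qquad0\le u\le\pi/2 .
$$
We continue with a second path: the model $b+\mathbb X(z)$ built as above from $Y+u(M-Y)$, as $u$ decreases from $1$ to $0$. At its end $b=0$.

The list of $4k$ pencils remains simple. Indeed, the blocks of all the matrices $\mathbb G,\mathbb G^*,\bar{\mathbb G},\mathbb G^\top$ are linearly independent linear forms in the $H_j$. So, after the starting point, each of the $4k$ pencils has variables of its own, whose coefficients span $M_d(\dC)$.

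The intensities remain positive. Without the term $z\mathbb G'$, the potential $U$ is subharmonic in $z$, by \cite{Br}. Since $M$ is a critical point of $\Lambda$, that term adds $\kappa\sin^2u\,|z|^2+O(|z|^3)$ to $U$ on the first path, and $\kappa|z|^2+O(|z|^3)$ on the second. We may therefore multiply $z$, in each pencil, by a smooth positive function of $u$ so that $\rho_s$ stays constant.

We now fix $\varepsilon$ small. By Lemmas \ref{le:entries} and \ref{le:path}, $\dE\Phi$ differs by $o(1)$ from its value for $k$ independent rescaled spherical ensembles. By Lemma \ref{le:sph}, the zeros of the latter converge to the union $\Pi$ of independent processes $\Gin(\rho_s)$.

\emph{Removing $\eta$.} Let $s_i$ be the singular values of $L(w/\sqrt n)$, and put
$$
r_n(w)=\sum_i\log\Big(1+\frac{\eta^2}{s_i^2}\Big)=v_n(w)-\log|\det L(w/\sqrt n)|^2,\qquad y_n(w)=\sum_i\frac{\eta^2}{\eta^2+s_i^2}.
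$$
Lemma \ref{le:wegner} gives $\dE y_n(w)^2\le Cn^{-2\varepsilon}$. We have $r_n\le2y_n$ when $y_n\le1/2$. Thus, in probability, $r_n\to0$ in measure on every disc. In particular $\det L\not\equiv0$ with probability tending to one.

We also have $r_n\le y_n\big(1+\log(1+\eta^2/s_{\min}^2)\big)$. For the spherical ensembles, $\mathbb P(s_{\min}\le u/n)\le Cu^2$ for all $u>0$, by \cite{Ed}. So $\dE r_n(w)\le Cn^{-\varepsilon}$ in that case, and $\dE\Phi\to\dE\exp(i\int\chi\,d\Pi)$.

The same limit holds for the original model, and for every $\chi$. The function $v_n$ is subharmonic, so the positive measures $\nu_n=\frac1{4\pi}\Delta v_n$ have tight masses on compact sets. Let $B$ be a centered disc of radius $\ell$ containing $\supp\chi$. Since $\Delta r_n\le4\pi\nu_n$, the function
$$
r_n(w)+2\int_{3B}\log\frac{6\ell}{|w-w'|}\,d\nu_n(w')
$$
is nonnegative and superharmonic on $3B$. Its infimum over $B$ is tight. By the weak Harnack inequality, its norm in $L^2(B)$ is tight, and so is that of $r_n$. Together with the convergence in measure, this gives $\int_Br_n\to0$ in probability. Hence the sum of $\chi$ over the zeros differs from $\int\chi\,d\nu_n$ by $o(1)$ in probability, and it converges in distribution to $\int\chi\,d\Pi$. This proves Theorem \ref{th:pencil}. \qed

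\section{Proof of Theorem \ref{th:main} and Corollary \ref{cor:comp}}

Throughout this section $q$ is non-composite. After a translation, $q(0)=0$.

\subsection{An irreducible linearization}

For a polynomial $\varphi$, define $\partial_j\varphi$ by $\varphi=\varphi(0)+\sum_j(\partial_j\varphi)X_j$. Let $\mathcal W$ be the span of the $\partial_{j_1}\cdots\partial_{j_l}q$, $l\ge1$. This space is finite-dimensional and contains $1$. For $z\ne0$ we define a pencil on $\mathcal W$ by
$$
A_0=I,\qquad A_j(z)\varphi=-\partial_j\varphi-z^{-1}\varphi(0)\,\partial_jq .
$$
The $\partial_j$ lower the degree, and $(\partial_{j_1}\cdots\partial_{j_l}q)(0)$ is the coefficient of $X_{j_1}\cdots X_{j_l}$ in $q$. Hence $A(z)(X)$ is the product of the unipotent matrix $I-\sum\partial_j\otimes X_j$ and of a block triangular matrix with diagonal $(I-q(X)/z,I,\dots,I)$. Therefore
\begin{equation}\label{eq:lin}
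\det A(z)(X)=\det\big(I-q(X)/z\big),\qquad U(A(z))=\int\log|1-\lambda/z|^2\,d\mu_q(\lambda).
\end{equation}

We need the following algebraic result of Vol\v{c}i\v{c}, which builds on \cite{HKV}.

\begin{thm}[Free Bertini theorem, {\cite[Corollary 4.1]{V}}]\label{th:bertini}
There is a finite set $\Sigma_0\ni0$ such that, for $z\notin\Sigma_0$ and all large $n$, $\det(z-q(X))$ is an irreducible polynomial in the entries of $X\in M_n(\dC)^g$.
\end{thm}

Below, $\sharp$ denotes the identity, the adjoint, the conjugation or the transposition. It acts on a number $z$ as on a $1\times1$ matrix.

\begin{lem}[Morphisms]\label{le:irr}
For $z\notin\Sigma_0$, the $A_j(z)$ have no common invariant subspace other than $0$ and $\mathcal W$. There are constants $c_\sharp$, with $c_{\rm id}=1$, such that for $z,z'\notin\Sigma_0$, a nonzero morphism between $A(z')$ and $A(z)^\sharp$ is a similarity and forces $z'=c_\sharp z^\sharp$.
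\end{lem}

\begin{proof}
Put $(A_j(z))_{j\ge1}$ in block triangular form with irreducible diagonal blocks. A nonzero block $(B_j)$ has, by Burnside's theorem, a product $B_{j_1}\cdots B_{j_l}$ which is not nilpotent. Taking for $X$ weighted pieces of a cyclic shift of length $l$, we see that $\det(I+\sum B_j\otimes X_j)$ is not constant for $n\ge l$. By Theorem \ref{th:bertini}, only one block is nonzero.

If there were other blocks, the first or the last would vanish. Then the $A_j(z)$, $j\geq1$, would have a common null vector, or their ranges would not span $\mathcal W$. A common null vector $\varphi$ makes $\varphi+\varphi(0)q/z$ constant, and $\deg\varphi<\deg q$ forces $\varphi=0$. The span of the ranges contains $\partial_jq=-zA_j(z)1$. It thus contains every $\partial_j\varphi$, and equals $\mathcal W$. This proves the first claim.

Since $A_0=I$, a morphism is an intertwiner, and a nonzero one is invertible by Schur's lemma. The two pencils then have the same determinant at every $X$. We compare the terms of top degree in \eqref{eq:lin}. The top-degree part of $q$ takes invertible values on $M_n(\dC)^g$ for all large $n$, by Amitsur's theorem \cite{Ro}. So $(z'/z^\sharp)^n$ depends only on $q$, $\sharp$ and $n$, and equals $1$ when $\sharp$ is the identity. Two consecutive values of $n$ determine $z'/z^\sharp$.
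\end{proof}

We fix a line $D$ containing $\{z:z=c_*\bar z\}$. For $z\notin\Sigma_0\cup D$, the list $A(z),A(z)^*$ is simple.

\subsection{The limit spectral measure}

Let $M(z,\eta)$ be the solution of \eqref{eq:dyson} for $A(z)$. The next proof is an operator scaling argument, in the spirit of \cite{Ka}.

\begin{lem}[Boundedness]\label{le:bounded}
Locally uniformly in $z\notin\Sigma_0$, and uniformly in $0<\eta\le1$:
\begin{itemize}
\item[(i)] $M=M(z,\eta)$ and $M^{-1}$ are bounded, and the eigenvalues of $\Re M$ have bounded ratios;
\item[(ii)] each of the tuples $(M_{21}A_j)_{j\ge1}$ and $(M_{12}A_j^*)_{j\ge1}$ is similar, through a matrix of bounded condition number, to a tuple with $\sum B_jB_j^*\le I$.
\end{itemize}
\end{lem}

\begin{proof}
Write $M^{-1}=\left(\begin{smallmatrix}\Gamma_1&ib\\ib^*&\Gamma_2\end{smallmatrix}\right)$ and $\Re M=\diag(Y_1,Y_2)$. From \eqref{eq:dyson} and block inversion,
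\begin{gather*}
\Gamma_1=\eta+\sum_{j\geq1} A_jY_2A_j^*,\qquad ib=iA_0+\sum_{j\geq1} A_jM_{21}A_j,\\
Y_2^{-1}=\Gamma_2+b^*\Gamma_1^{-1}b,\qquad M_{21}=-iY_2b^*\Gamma_1^{-1}.
\end{gather*}
Put $\alpha=\Gamma_1^{-1/2}$, $\beta=Y_2^{1/2}$ and $A'_j=\alpha A_j\beta$. Then $\sum_{j\ge1}A'_jA_j'^*\le I$, $\|\alpha b\beta\|\le1$ and $M_{21}=-i\beta(\alpha b\beta)^*\alpha$. So $A_0'$ is bounded as well, and so is
$$
\tfrac12\Tr M\cV(M)=\Tr Y_2(\Gamma_2-\eta)+\Re\sum_{j\geq1}\Tr(A_jM_{21})^2 .
$$
By \eqref{eq:pot}, $\Lambda(M)=-\frac12\Tr M\cV(M)-\log\det M$ is bounded above. Hence $\det(\alpha\beta)^2=\det M$ is bounded away from $0$.

Let $\alpha_1\ge\dots\ge\alpha_d$ and $\beta_1\ge\dots\ge\beta_d$ be the eigenvalues of $\alpha$ and $\beta$. Let $1\le l<d$. By Lemma \ref{le:irr} and compactness, $\max_{j\ge0}\|\pi'A_j\pi\|\ge1/C$ for all orthogonal projections $\pi,\pi'$ of ranks $l$ and $d-l$. Taking spectral projections of $\beta$ and $\alpha$, we get $\alpha_{d-l}\beta_l\le C$. Also $\alpha_1\beta_d\le\|A_0'\|$.

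The $d$ numbers $\alpha_{d+1-l}\beta_l$ are thus bounded above, and their product is bounded below. So each is of order one, and $\alpha_{d-l}\le C\alpha_{d+1-l}$. It follows that all eigenvalues of $Y_2$ and $\Gamma_1$ have the same order $y$, and that $M_{21}$ is bounded. From $\Tr Y_2=\Tr Y_1\le\Tr\Gamma_1^{-1}$ we get $y\le C$. Finally $\beta^{-1}M_{21}A_j\beta=-i(\alpha b\beta)^*A'_j$. The same argument applies to $A^*$, and \eqref{eq:dyson} bounds $M^{-1}$.
\end{proof}

The function $M(z,\eta)$ is semi-algebraic. By Lemma \ref{le:bounded}, the limit $M(z)=\lim_{\eta\downarrow0}M(z,\eta)$ exists for $z\notin\Sigma_0$ and is semi-algebraic. Either $\Re M(z)>0$, and then $A(z)$ is a bulk pencil, or $\Re M(z)=0$. By \eqref{eq:pot} and \eqref{eq:lin}, on $\dC\setminus\Sigma_0$,
\begin{equation}\label{eq:mu}
U(A(z))=\Lambda(M(z)),\qquad \mu_q=\frac1\pi\,\partial_{\bar z}\sum_{j\ge1}\Tr\big(M(\partial_z\bA_j)M\bA_j\big).
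\end{equation}
The sum is $\partial_zU(A(z))$ in the sense of distributions, as one sees by differentiating \eqref{eq:pot} in $z$ and using bounded convergence.

\begin{lem}[Continuity]\label{le:cont}
The function $M(z)$ is continuous outside $\Sigma_0\cup D$.
\end{lem}

\begin{proof}
Fix such a point $z$. Consider the limits of $M(z_l)$ along sequences $z_l\to z$. They solve \eqref{eq:dyson} with $\eta=0$, and inherit the properties in Lemma \ref{le:bounded}. If one of them has positive real part, Lemma \ref{le:stab} gives the continuity.

Otherwise, let $M,M'$ be two of them, with zero real parts. Put $B_j=M_{21}A_j$ and $B'_j=M'_{12}A_j^*$. Equation \eqref{eq:dyson} gives
$$
iB_0=I-\sum_{j\geq1}B_j^2,\qquad iB'_0=I-\sum_{j\geq1}B_j'^2,\qquad T=\sum_{j\geq1}B_jTB_j'^*\quad\text{for }T=M_{21}-M'_{21}.
$$
By the first two identities and Lemma \ref{le:irr}, the tuples $(B_j)_{j\ge1}$ and $(B'_j)_{j\ge1}$ are irreducible.

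Suppose that $T\ne0$. After two changes of basis and a scaling of $T$, we have $\sum B_jB_j^*\le I$, $\sum B'_jB_j'^*\le I$ and $\|T\|=1$. Let $v$ be a unit vector with $\|Tv\|=1$. Then $1=\sum_j(B_j^*Tv,TB_j'^*v)$. Equality in the Cauchy--Schwarz inequality gives $TB_j'^*v=B_j^*Tv$ and $\|TB_j'^*v\|=\|B_j'^*v\|$. So $\ker(I-T^*T)$ is invariant under the $B_j'^*$, and is the whole space. Thus the two tuples are similar. This yields a nonzero morphism between $A(z)$ and $A(z)^*$, which is impossible since $z\notin D$. Hence $M=M'$.
\end{proof}

\subsection{End of proof of Theorem \ref{th:main} and Corollary \ref{cor:comp}}

A semi-algebraic function is real-analytic outside a thin set. By \eqref{eq:mu}, there is a thin set $\Sigma\supset\Sigma_0$ outside which $M(z)$ is real-analytic and $\mu_q$ has a real-analytic, semi-algebraic density $f_q$. We add to $\Sigma$ the boundaries of $\{\Re M>0\}$ and of $\{f_q>0\}$. Then $f_q>0$ on $\supp\mu_q\setminus\Sigma$.

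By Lemma \ref{le:cont} and \eqref{eq:mu}, the measure $\mu_q$ is the $\bar z$-derivative of a continuous function outside $\Sigma_0\cup D$. There, a disc of radius $\ell$ has mass $o(\ell)$, locally uniformly. So arcs of finite length have no mass. Moreover $\mu_q$ has no atom, because its logarithmic potential is finite everywhere (by \cite{SS}, see \cite{CKMYZ}). Hence every thin set has zero mass outside $D$. This proves Theorem \ref{th:main}(i), and we remain free to enlarge $\Sigma$.

We next check that $A(z)$ is a bulk pencil on $\supp\mu_q\setminus\Sigma$. Suppose that $\Re M=0$ near some $z\notin\Sigma$. There,
$$
U(A(z))=2\Re\Big(i\Tr M_{21}+\tfrac12\sum_{j\geq1}\Tr(A_j(z)M_{21})^2-d-\log\det M_{21}\Big).
$$
The expression in parentheses is holomorphic in $(z,M_{21})$, and $M_{21}(z)$ is a critical point of it. Its value at $M_{21}(z)$ is therefore holomorphic in $z$. So $U$ is harmonic and $f_q=0$ near $z$, as required.

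Now let $p=h(q)$ be non-reciprocal. We consider the points $\zeta\notin\Sigma_0$ for which there are $\sharp\ne{\rm id}$ and $\zeta'\notin\Sigma_0$ such that $h(\zeta')=h(\zeta)$ and $A(\zeta')$ is similar to $A(\zeta)^\sharp$. By Lemma \ref{le:irr}, they satisfy $h(c_\sharp\zeta^\sharp)=h(\zeta)$. If $\zeta^\sharp=\bar\zeta$, this equation defines a thin set. For the transposition there are only finitely many such points. Otherwise, the polynomial identities
$$
h(c_\top\zeta)=h(\zeta),\qquad\det\big(\zeta-q(X)/c_\top\big)=\det\big(\zeta-q(\omega_1X_1^\top,\dots,\omega_gX_g^\top)\big)
$$
would hold for all $\zeta$, and $p$ would be reciprocal. We enlarge $\Sigma$ so that it contains all these points and the zeros of $h'$. The set $h(\Sigma)$ is thin.

Let $z_0\notin h(\Sigma)$, and let $\zeta_s(z)$ be the local holomorphic solutions of $h(\zeta)=z_0+z$. Near $z_0$, the eigenvalues of $p(H)$ are the points $z_0+z$ at which $\prod_s\det A(\zeta_s(z))(H)$ vanishes, with the same multiplicities.

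If $\zeta_s(0)\notin\supp\mu_q$, then $\zeta_s(0)$ is outside the spectrum of $q(x)$, which equals $\supp\mu_q$ by \cite[Theorem 1.3]{CKMYZ}. So $A(\zeta_s(0))(x)$ is invertible. By Theorem \ref{th:strong}, w.o.p.\ the corresponding factor has no zero in a fixed neighborhood of $0$.

The other pencils $A(\zeta_s(z))$ satisfy the assumptions of Theorem \ref{th:pencil}. They are bulk pencils, and their list is simple by Lemma \ref{le:irr} and the choice of $\Sigma$. By \eqref{eq:lin},
$$
\rho_s=f_q(\zeta_s(0))\,/\,|h'(\zeta_s(0))|^2>0 .
$$
This proves Corollary \ref{cor:comp}. The case where $h$ is a translation is Theorem \ref{th:main}(ii). \qed

\end{document}
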